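\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{cond}[thm]{Condition}
\newtheorem{ex}[thm]{Example}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\inp}[2]{\langle #1 , #2 \rangle}
\newcommand{\norm}[1]{\| #1 \|}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\numberwithin{equation}{section}

\begin{document}

\title[$L^p$-cohomology and $L^p$-spectra]{On the $L^p$-cohomology and the
$L^p$-spectra of symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Riemannian symmetric space of non-compact type. For every $p \in (2,\infty)$ we
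determine the lowest degree in which the unreduced $L^p$-cohomology of $X$ is nonzero, and we
decide whether it is Hausdorff in that degree. For every $p \in (1,2)$ we determine the highest
such degree. The answer is an explicit step function of $p$, defined in terms of roots.

We also compute the $L^p$-spectrum of every invariant elliptic operator on $X$, in particular of
the Hodge Laplacian in all degrees, and of every Hecke operator of a semisimple group over a
non-archimedean local field. All this comes from a comparison between $L^p (G)$ and the simple
modules of a Banach completion of the Hecke algebra of $G$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $G$ be a connected non-compact semisimple linear Lie group, $K$ a maximal compact subgroup
and $X = G/K$. The $L^p$-cohomology $L^p H^* (X)$ is the cohomology of the complex of differential
forms $\omega$ such that both $\omega$ and $d \omega$ are in $L^p$. We do not take the closure of
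the space of exact forms, so $L^p H^i (X)$ need not be Hausdorff. These spaces are quasi-isometry
invariants, and the problem of finding the pairs $(p,i)$ for which they vanish goes back to Gromov
\cite[\S 8]{Gro}. For $p = 2$ it is solved by the Plancherel theorem \cite{Bor}, a tool which is
not available for other $p$.

We locate the degree in which the $L^p$-cohomology begins when $p>2$, and the degree in which it
ends when $p<2$. Let $\mf a_0$ be a maximal split abelian subspace of $\mathrm{Lie}(G)$, $W$ its Weyl
group and $\rho$ half the sum of the positive restricted roots, counted with multiplicity. Put
\[
C = \conv (W \rho) \subset \mf a_0^* .
\]
A standard parabolic subgroup $P = {}^0\! M A_P N$ is called cuspidal if ${}^0\! M$ has discrete
series. In that case we write $q_P = \frac12 \dim ({}^0\! M / K \cap {}^0\! M)$. Choose a Cartan
subalgebra $\mf h \supset \mf a_P$ of $\mathrm{Lie}({}^0\! M A_P)$ and a positive system of complex
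roots containing those of $N$, with half sum $\rho_{\mf h}$. Let $W^P$ be the set of shortest
representatives for $W({}^0 \mf m_\C) \backslash W (\mf g_\C)$. For $0 \leq t \leq 1$ we define
\begin{equation}\tag{$*$}\label{eq:k}
k(t) = \min \big\{ \ell (w) + q_P \;:\; P \text{ cuspidal},\; w \in W^P ,\;
(w \rho_{\mf h}) |_{\mf a_P} \in t C \big\} .
\end{equation}
This is a non-increasing step function. We say that it jumps at $t>0$ if $k(t') > k(t)$ for all
$t' < t$. That happens only finitely many times.

\begin{thmintro}\label{thm:1} \textup{(see Theorem \ref{thm:coh})} \\
Let $2 < p < \infty$, $t = 1 - 2/p$, $k = k(t)$ and $1/p + 1/p' = 1$.
\begin{enumerate}[\textup{(}a\textup{)}]
\item $L^p H^i (X) = 0$ for all $i < k$.
\item If \eqref{eq:k} does not jump at $t$, then $L^p H^k (X)$ is nonzero and Hausdorff.
\item If \eqref{eq:k} jumps at $t$, then $L^p H^k (X) = 0$ and $L^p H^{k+1}(X)$ is not Hausdorff.
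\item The largest $i$ with $L^{p'} H^i (X) \neq 0$ is $\dim X - k$.
\end{enumerate}
\end{thmintro}

For instance, for $G = \SL_4 (\C)$ the first nonzero degree is $6$ on $(2,3]$, $5$ on $(3,4]$, $4$
on $(4,6]$ and $3$ on $(6,\infty)$. The cohomology in that degree is Hausdorff except at
$p = 3,4,6$.

The second problem that we solve is the determination of the $L^p$-spectrum of the Hodge
Laplacian on $X$. The result holds in much greater generality. Let $G$ be a semisimple group over
any local field and let $\tau$ be a finite dimensional representation of $K$. An invariant operator
$D$ on the sections of $G \times_K \tau$ also acts on the finite dimensional space
$\pi_\tau = (\pi \otimes \tau)^K$, for every admissible $G$-representation $\pi$.

\begin{thmintro}\label{thm:2} \textup{(see Theorems \ref{thm:spec} and \ref{thm:Casimir})} \\
Let $D$ be an invariant elliptic differential operator of positive order (archimedean case) or any
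Hecke operator (non-archimedean case), and let $1 \leq p \leq \infty$. The $L^p$-spectrum of $D$ is
the set of its eigenvalues on the spaces $I_P^G (\delta \otimes \nu)_\tau$, where $P$ runs over the
standard parabolic subgroups, $\delta$ over the discrete series of their Levi factors, and
$\mathrm{Re}\, \nu \in |1 - 2/p| \, C$.

For the Hodge Laplacian in any degree this is an explicit finite union of parabolic regions and
points.
\end{thmintro}

We compare this with earlier work. Pansu computed the $L^p$-cohomology of real hyperbolic spaces
\cite{Pan}, and degree one is understood for all connected Lie groups \cite{CoTe}. In higher rank,
Bourdon and R\'emy proved vanishing in certain ranges of degrees \cite{BoRe1}, and non-vanishing in
degree equal to the real rank for large $p$ \cite{BoRe2}. Gromov's question about vanishing below the
rank is studied in \cite{Lop,BaSa}. For general $X$ and $p \neq 2$, the first nonzero degree and
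the Hausdorff property in that degree were, to our knowledge, not known. The $L^p$-spectrum of the
Laplacian on functions on $X$ is due to Lohou\'e--Rychener \cite{LoRy} and Taylor \cite{Tay}. For
forms the case of real hyperbolic space was settled by Charalambous and Lu \cite{ChLu}, and Ammann
and Gro{\ss}e treated Dirac operators on products with hyperbolic spaces \cite{AmGr}. For affine
buildings, Kamber \cite{Kam} related $\ell^p$-spectra of Hecke operators to representations with
$L^{p+\epsilon}$ matrix coefficients.

Theorem \ref{thm:1} is not a complete computation of $L^p H^* (X)$. For $p>2$ we do not determine the
cohomology above the first nonzero degree, nor for $p<2$ that below the last nonzero degree.

Our method replaces the Plancherel theorem by a Banach completion $\mc A_t$ of the Hecke algebra.
This algebra acts on $L^p$ and its simple modules are finite dimensional, so they can be listed with
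the Langlands classification. If a complex is exact in low degrees on all these simple modules, it
has a contracting homotopy in those degrees with coefficients in $\mc A_t$. Conversely, a cohomology
class of a simple module produces a closed form whose $L^p$-norm on balls grows polynomially, and
that is incompatible with exactness on $L^p$. Several ingredients are classical. The boundedness on
$L^p$ is Herz's majorization principle \cite{Her}, the use of polynomial identities is due to
Godement \cite{God}, and the growth argument is of the kind used by Shnol for Schr\"odinger
operators. Algebraic criteria for the vanishing of cohomology with unitary coefficients, in a
similar spirit, appear in \cite{BaNo}.

Section \ref{sec:group} describes the irreducible representations with a prescribed rate of decay,
and Section \ref{sec:Hecke} identifies them with the simple $\mc A_t$-modules. The comparison theorem
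for elliptic complexes is in Section \ref{sec:comparison}. Theorems \ref{thm:1} and \ref{thm:2} are
deduced from it in Sections \ref{sec:coh} and \ref{sec:spec}.

\section{Semisimple groups over local fields}
\label{sec:group}

In Sections \ref{sec:group}--\ref{sec:comparison}, $G$ is either a connected semisimple linear Lie
group (the archimedean case) or the group of rational points of a connected semisimple group over a
non-archimedean local field. Fix a minimal parabolic subgroup $P_0 = M_0 N_0$ and a maximal compact
subgroup $K$ in good position, special in the non-archimedean case. Let $\mf a_0, W, \rho$ and
$C = \conv (W \rho)$ be as in the introduction. Since $-\rho \in W \rho$, we have $-C = C$.

Let $H : G \to \mf a_0$ be the Iwasawa projection for $G = N_0 M_0 K$, normalized so that
$e^{2 \inp{\rho}{H(m)}}$ is the modulus of $\mathrm{Ad}(m)$ on $N_0$ for $m \in M_0$. Let $M_0^+$ be
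the set of $m \in M_0$ with $H(m)$ dominant. For $g \in K m K$ with $m \in M_0^+$ we put
$|g| = \norm{H(m)}$, using a $W$-invariant Euclidean norm. This is a proper symmetric subadditive
function, and we write $B_n = \{ g \in G : |g| \leq n \}$.

\subsection{Spherical functions} \

For $\nu \in \mf a_0^*$ we have the positive $K$-biinvariant function
\[
\varphi_\nu (g) = \int_K e^{\inp{\nu + \rho}{H(kg)}} \, dk .
\]
It is $W$-invariant and convex in $\nu$, and it satisfies
\begin{equation}\label{eq:product}
\varphi_\nu (g^{-1}) = \varphi_{-\nu}(g) , \qquad
\int_K \varphi_\nu (g k h) \, dk = \varphi_\nu (g) \varphi_\nu (h) .
\end{equation}
For $0 \leq t \leq 1$ we abbreviate $\phi_t = \varphi_{t \rho}$. Then $\phi_1 = 1$,
$\phi_t (g^{-1}) = \phi_t (g)$ and
\begin{equation}\label{eq:convex}
\varphi_\nu \leq \phi_t \quad \text{for all } \nu \in t C .
\end{equation}
When $a,b$ stay in a compact set, $\phi_t (a g b) / \phi_t (g)$ is bounded.

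For $m \in M_0^+$ and $k \in K$ one has $\inp{\rho}{H(km)} \leq \inp{\rho}{H(m)}$. Together with
Harish-Chandra's estimate for $\phi_0$ (see \cite[Proposition 7.15]{Kna} and
\cite[Lemme II.1.1]{Wal}) this gives
\begin{equation}\label{eq:decay}
\phi_t (m) \leq c \, (1 + |m|)^N e^{(t-1) \inp{\rho}{H(m)}} \qquad (m \in M_0^+)
\end{equation}
for suitable $c, N$. In the Cartan decomposition the Haar measure has density
$O (e^{2 \inp{\rho}{H(m)}})$. Hence, for $2 \leq p < \infty$ and $t = 1 - 2/p$:
\begin{equation}\label{eq:growth}
\int_{B_n} \phi_t^p \text{ grows at most polynomially in } n, \quad \text{and} \quad
\phi_{t'} \in L^p (G) \text{ for } t' < t .
\end{equation}

\subsection{Irreducible representations with a given decay} \

In the archimedean case we identify admissible representations with the same underlying
$(\mf g,K)$-module. Matrix coefficients are always taken between $K$-finite vectors.

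An induction datum is a triple $\xi = (P,\delta,\nu)$. Here $P = MN$ is a standard parabolic
subgroup, $\delta$ is an irreducible unitary $M$-representation which is square-integrable modulo
centre, and $\nu \in \mf a_{P,\C}^* \subset \mf a_{0,\C}^*$. The normalized induced representation
$I(\xi) = I_P^G (\delta \otimes \nu)$ has finite length. We write
\[
\Xi_t = \{ (P,\delta,\nu) : \mathrm{Re}\, \nu \in t C \} .
\]

\begin{lem}\label{lem:Langlands}
For $0 \leq t \leq 1$ and an irreducible admissible $G$-representation $\pi$, the following are
equivalent.
\begin{enumerate}[\textup{(}i\textup{)}]
\item Every matrix coefficient of $\pi$ is $O(\phi_t)$.
\item Every matrix coefficient of $\pi$ satisfies a bound of the form \eqref{eq:decay} on $M_0^+$.
\item $\pi$ embeds in $I(\xi)$ for some $\xi \in \Xi_t$.
\item $\pi$ is a subquotient of $I(\xi)$ for some $\xi \in \Xi_t$.
\end{enumerate}
\end{lem}
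\begin{proof}
The implications (i) $\Rightarrow$ (ii) and (iii) $\Rightarrow$ (iv) are clear.

(iv) $\Rightarrow$ (i). The matrix coefficients of $\delta$ are bounded by multiples of the
spherical function $\varphi_0^M$ of $M$ \cite{CHH}. A matrix coefficient of $I(\xi)$ has the form
$\int_K \inp{f(kg)}{\tilde f (k)} dk$, where $f|_K$ and $\tilde f |_K$ take their values in finite
dimensional spaces of $K \cap M$-finite vectors. Write $kg \in N m(kg) K$ with $m(kg) \in M$. Up to
a constant, the coefficient is bounded by
\[
\int_K \varphi_0^M (m(kg)) \, e^{\inp{\mathrm{Re}\, \nu + \rho_P}{H(m(kg))}} dk =
\varphi_{\mathrm{Re}\, \nu}(g) .
\]
Now apply \eqref{eq:convex}.

(ii) $\Rightarrow$ (iii). Property (ii) also holds for the contragredient $\tilde \pi$. We use the
Langlands classification \cite[\S IV.4 and \S XI.2]{BoWa}. It says that $\tilde \pi$ is a quotient of
$I_Q^G (\sigma \otimes \nu)$, with $Q$ standard, $\sigma$ tempered and $\nu \in \mf a_Q^*$ dominant.
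Moreover some matrix coefficient $f$ of $\tilde \pi$ satisfies
\[
\lim_{n \to \infty} e^{n \inp{\rho - \nu}{H(a)}} |f(a^n)| > 0
\]
for every $a \in A_Q$ with $H(a)$ in the open positive chamber of $\mf a_Q$. By (ii),
$\inp{\nu}{Y} \leq t \inp{\rho}{Y}$ for all dominant $Y \in \mf a_Q$.

Let $Y \in \mf a_0$ be dominant. Its orthogonal projection $Y_Q \in \mf a_Q$ is dominant, and
$\inp{\rho}{Y - Y_Q} \geq 0$. Therefore
\[
\inp{\nu}{Y} = \inp{\nu}{Y_Q} \leq t \inp{\rho}{Y_Q} \leq t \inp{\rho}{Y} .
\]
As $\nu$ is dominant, this means that $\nu \in tC$. The tempered representation $\sigma$ is a direct
summand of a representation induced from some $\delta$ which is square-integrable modulo centre
(\cite[Theorem 8.53]{Kna}, \cite[Proposition III.4.1]{Wal}). So $\tilde \pi$ is a quotient of
$I(P,\delta,\nu)$ for some standard $P \subset Q$, and $\pi$ embeds in $I(P,\tilde \delta, -\nu)$.
\end{proof}

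We denote the set of these $\pi$ by $\Irr_t (G)$. It is stable under taking contragredients.

\section{Completions of Hecke algebras}
\label{sec:Hecke}

Let $(\tau,V)$ be a finite dimensional continuous unitary representation of $K$. Let $\mc D$ be the
convolution algebra of compactly supported $\End (V)$-valued distributions $u$ on $G$ with
\begin{equation}\label{eq:spherical}
u (k_1 g k_2) = \tau (k_1) u(g) \tau (k_2) \qquad (k_1,k_2 \in K) .
\end{equation}
Its unit is the measure $\tau (k) dk$ on $K$. The Hecke algebra $\mc H$ is the two-sided ideal of
smooth functions in $\mc D$. In the non-archimedean case $\mc H = \mc D$. The algebra $\mc D$ acts
on distributional sections of $G \times_K V$ by
\begin{equation}\label{eq:action}
(u \omega)(x) = \int_G u(g) \omega (xg) \, dg .
\end{equation}
In the archimedean case the invariant differential operators are the elements supported on $K$.
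The space of $L^r$-sections is denoted $L^r_\tau$.

For an admissible representation $\pi$ of finite length, $\mc D$ acts on the finite dimensional
space $\pi_\tau = (\pi \otimes V)^K$ by $\int_G \pi (g) \otimes u(g) \, dg$. The functor
$\pi \mapsto \pi_\tau$ is exact. For every $K$-finite $\tilde v \in \tilde \pi$ the map
\begin{equation}\label{eq:coeff}
x \mapsto c_{x,\tilde v} , \qquad c_{x,\tilde v}(g) = \inp{\pi (g) x}{\tilde v} \in V ,
\end{equation}
intertwines this action with \eqref{eq:action}.

Let $\mc A_t$ be the Banach space of measurable functions satisfying \eqref{eq:spherical} and
\[
\norm{f}_t := \int_G \norm{f(g)} \, \phi_t (g) \, dg < \infty .
\]
It contains $\mc H$ as a dense subspace. We put $\mc A_t^+ = \C 1 + \mc A_t$.

\begin{lem}\label{lem:Herz}
\begin{enumerate}[\textup{(}a\textup{)}]
\item $\mc A_t$ is a Banach algebra.
\item If $|1 - 2/r| \leq t$, then $\mc A_t$ acts on $L^r_\tau$ by \eqref{eq:action}, and $f$ has
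operator norm at most $\norm{f}_t$.
\item For $\pi \in \Irr_t (G)$ the action of $\mc H$ on $\pi_\tau$ extends continuously to
$\mc A_t$, and \eqref{eq:coeff} is $\mc A_t$-equivariant.
\end{enumerate}
\end{lem}
\begin{proof}
The function $F(g) = \norm{f(g)}$ is $K$-biinvariant, so (a) follows from \eqref{eq:product}.

(b) For $r \in \{1,\infty\}$ we have $\phi_t = 1$ and the claim is clear. For other $r$ it suffices
to bound the positive operator $T \eta (x) = \int F(g) \eta (xg) dg$ on $L^r (G/K)$. The function
$e_s (x) = e^{(1+s) \inp{\rho}{H(x)}}$ is an eigenfunction of both $T$ and its transpose, with
eigenvalue $\int F \phi_{|s|}$. Take $s = 2/r - 1$ and $y = e_s^{1/r'}$. Then $y^{r'} = e_s$ and
$y^r = e_{-s}$. The Schur test gives $\norm{T} \leq \int F \phi_{|s|} \leq \norm{f}_t$.

(c) This follows from $\inp{f x}{\tilde v} = \int f(g) c_{x,\tilde v}(g) dg$ and
$c_{x,\tilde v} = O(\phi_t)$.
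\end{proof}

\begin{prop}\label{prop:simple}
Let $S$ be a simple $\mc A_t^+$-module with $\mc A_t S \neq 0$. Then $S$ embeds in $\pi_\tau$ for
some $\pi \in \Irr_t (G)$.
\end{prop}
\begin{proof}
By the Gelfand--Raikov theorem, the modules $\pi_\tau$ with $\pi$ irreducible and unitary separate
the elements of $\mc H$. Their dimensions are bounded by some $n$, by the uniform admissibility
theorems of Harish-Chandra \cite[Theorem 8.1]{Kna} and Bernstein \cite{Ber}. Thus $\mc H$ satisfies
the standard polynomial identity of degree $2n$, and by continuity so does $\mc A_t$. Maximal left
ideals of $\mc A_t^+$ are closed, so $S$ is a Banach module. Its commutant is $\C$ by the
Gelfand--Mazur theorem. The Jacobson density theorem and the polynomial identity then imply that
$\dim S \leq n$. Since $\mc H$ is dense in $\mc A_t$, it surjects onto $\End (S)$.

For $x \in S$ and $\lambda \in S^*$ the functional $f \mapsto \lambda (fx)$ on $\mc A_t$ is
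continuous. Hence
\begin{equation}\label{eq:Phi}
\lambda (f x) = \int_G \tr \big( f(g) \Phi_{\lambda,x}(g) \big) dg
\end{equation}
for a unique $\End (V)$-valued function $\Phi_{\lambda,x} = O(\phi_t)$ with
$\Phi_{\lambda,x} (k_1 g k_2) = \tau (k_2)^{-1} \Phi_{\lambda,x} (g) \tau (k_1)^{-1}$. Uniqueness gives
$\Phi_{\lambda, f x}(g) = \int f(h) \Phi_{\lambda,x}(gh) dh$. So for suitable $\lambda$ and
$v \in V$, the map $x \mapsto \Phi_{\lambda,x}(\cdot) v$ embeds the $\mc H$-module $S$ in the space of
sections of $G \times_K V$. Its image $S'$ satisfies $S' = \mc H S'$. Consequently $S'$ consists of
smooth sections and is stable under $\mc D$.

Let $E$ be the representation generated, under the right regular action, by the scalar components
of the elements of $S'$. In the archimedean case these components are $K$-finite and
$Z(\mf g)$-finite, so $E$ is a $(\mf g,K)$-module of finite length. In the non-archimedean case $E$ is
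a finitely generated smooth representation. Either way $E$ has an irreducible admissible quotient
$\pi$. The induced $\mc H$-homomorphism $S \to \pi_\tau$ is nonzero, hence injective.

Take $0 \neq x \in S$. For $\tilde v \in \tilde \pi$ of a $K$-type occurring in $\tau$, the
components of $c_{x,\tilde v}$ are linear combinations of entries of functions $\Phi_{\lambda,x}$, by
\eqref{eq:Phi}. Thus $\pi$ has a nonzero matrix coefficient which is $O(\phi_t)$. By irreducibility
all others are obtained from it by convolution with test functions on both sides. Therefore
$\pi \in \Irr_t (G)$, and by continuity the embedding is $\mc A_t$-equivariant.
\end{proof}

To compose with differential operators we need a smoother algebra. We define
\[
\mc J = \mc H + \mathrm{span} (\mc H \mc A_t \mc H) \subset \mc A_t .
\]
It is a $\mc D$-bimodule and $\mc J \mc A_t^+ \mc J \subset \mc J$. Every $j \in \mc J$ is a sum of
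terms which begin and end with a factor from $\mc H$. Hence $\mc D + \mc J$ is an associative
algebra which acts on $\pi_\tau$ for $\pi \in \Irr_t (G)$. For the same reason, if $u \in \mc D$,
$\omega \in L^r_\tau$ and $|1 - 2/r| \leq t$, then
\begin{equation}\label{eq:assoc}
u (j \omega) = (u j) \omega , \qquad \text{and} \qquad j (u \omega) = (j u) \omega
\quad \text{whenever } u \omega \in L^r_\tau .
\end{equation}

\section{Elliptic complexes}
\label{sec:comparison}

\subsection{Ellipticity and contracting homotopies} \

Suppose that $\tau = \bigoplus_{i \geq 0} \tau_i$ is graded, and let $1_i \in \mc D$ be the
projection on $\tau_i$. Let $d \in \mc D$ be of degree 1, with $d^2 = 0$. Throughout this section we
assume:

\begin{cond}\label{cond:elliptic}
There exists $Q \in \mc D$ of degree $-1$, given by a finite measure, such that
$1 - d Q - Q d \in \mc H$.
\end{cond}

In the non-archimedean case this holds with $Q = 0$. Notice that $Q$ is bounded on every $L^r_\tau$.

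We write $H^i (\pi)$ for the cohomology of $(\pi_\tau ,d)$, and $H^i (L^r)$ for the cohomology of
\[
\mc W^r = \{ \omega \in L^r_\tau : d \omega \in L^r_\tau \} .
\]
The operator $d$ with domain $\mc W^r$ is closed. We call $H^i (L^r)$ Hausdorff if the exact elements
of degree $i$ form a closed subspace of $L^r_\tau$.

\begin{prop}\label{prop:homotopy}
Suppose that $H^i (\pi) = 0$ for all $i < k$ and all $\pi \in \Irr_t (G)$. Then there exists
$h \in Q + \mc J$ of degree $-1$ such that $\Pi := 1 - d h - h d$ lies in $\mc J$ and
$\Pi 1_i = 0$ for all $i < k$. In particular $\Pi d 1_i = 0$ for all $i < k$.
\end{prop}
\begin{proof}
The element $\Pi$ commutes with $d$ and with every $1_i$, which explains the last statement. We start
with $h = Q$ and improve $h$ one degree at a time. So let $i < k$ and suppose that $\Pi 1_l = 0$ for
all $l < i$. Write $\Pi_l = \Pi 1_l$. Then $\Pi_i d = d \Pi_{i-1} = 0$, and therefore
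\begin{equation}\label{eq:idem}
(1 - \Pi_i) \Pi_i = \Pi_i (1 - \Pi) = \Pi_i (d h + h d) = \Pi_i h d .
\end{equation}
We claim that the left ideal
\[
\mc L = \mc A_t^+ (1 - \Pi_i) + \mc A_t^+ \mc H d 1_i
\]
is all of $\mc A_t^+$. If not, it is contained in a maximal left ideal. The quotient by that ideal
is a simple module with a vector $x \neq 0$ such that $\Pi_i x = x$ and $(\mc H d 1_i) x = 0$. By
Proposition \ref{prop:simple} we may assume that $x \in \pi_\tau$ with $\pi \in \Irr_t (G)$. Then $x$
has degree $i$ and $d x = 0$. Since $H^i (\pi) = 0$ we can write $x = d y$. But then
$x = \Pi_i d y = 0$, a contradiction.

So there are $b, a_j \in \mc A_t^+$ and $u_j \in \mc H$ with
\[
1 = b (1 - \Pi_i) + \sum\nolimits_j a_j u_j d 1_i .
\]
We multiply this by $\Pi_i$ on both sides. With \eqref{eq:idem} and $d \Pi_i = \Pi_{i+1} d$ we find
\[
\Pi_i^2 = \Big( \Pi_i b \Pi_i h + \sum\nolimits_j \Pi_i a_j u_j \Pi_{i+1} \Big) d \; \in \; \mc J d .
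\]
By \eqref{eq:idem} again, $\Pi_i = \Pi_i^2 + \Pi_i h d \in \mc J d$. Thus $\Pi_i = g d$ for some
$g \in \mc J$, which we may take in $1_i \mc J 1_{i+1}$. Replacing $h$ by $h + g$ replaces $\Pi$ by
$\Pi - g d - d g \in \mc J$, and this element vanishes in all degrees $\leq i$.
\end{proof}

\subsection{Comparison with $L^p$} \

\begin{thm}\label{thm:main}
Let $2 \leq p \leq \infty$, $t = 1 - 2/p$ and $k \geq 0$. The following are equivalent.
\begin{enumerate}[\textup{(}i\textup{)}]
\item $H^i (\pi) = 0$ for all $i \leq k$ and all $\pi \in \Irr_t (G)$.
\item $H^i (I(\xi)) = 0$ for all $i \leq k$ and all $\xi \in \Xi_t$.
\item $H^i (L^p) = 0$ for all $i \leq k$, and $H^{k+1}(L^p)$ is Hausdorff.
\item Statement \textup{(iii)} holds for $L^r$, for all $r$ with $p' \leq r \leq p$.
\end{enumerate}
\end{thm}
\begin{proof}
(i) $\Leftrightarrow$ (ii). By Lemma \ref{lem:Langlands} all constituents of $I(\xi)$ lie in
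$\Irr_t (G)$, so (i) implies (ii). For the converse we use induction on $k$. Embed
$\pi \in \Irr_t (G)$ in some $I(\xi)$ with $\xi \in \Xi_t$. In the exact sequence
$H^{k-1}(I(\xi) / \pi) \to H^k (\pi) \to H^k (I(\xi))$ the first term vanishes by induction and the
last by (ii).

(i) $\Rightarrow$ (iv). Apply Proposition \ref{prop:homotopy} with $k+1$. By Lemma \ref{lem:Herz}.b,
$h$ is bounded on $L^r_\tau$. By \eqref{eq:assoc},
\[
\omega = d (h \omega) + h (d \omega) \qquad \text{for all } \omega \in \mc W^r \text{ of degree } \leq k .
\]
This gives the vanishing. It also shows that the exact elements of degree $k+1$ are precisely the
$\eta \in L^r_\tau$ of that degree with $d (h \eta) = \eta$. That is a closed condition.

(iv) $\Rightarrow$ (iii) is trivial.

(iii) $\Rightarrow$ (i). By induction we may assume that (i) holds in degrees $< k$. Let $h$ and $\Pi$
be as in Proposition \ref{prop:homotopy}, so that $\Pi$ kills all exact elements of degree $k$.
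Suppose that $H^k (\pi) \neq 0$ for some $\pi \in \Irr_t (G)$, and let $x_0$ be a cocycle which is not
exact. Then $x = \Pi x_0 = x_0 - d h x_0$ is a nonzero cocycle with $\Pi x = x$. Choose $\tilde v$
such that $c = c_{x,\tilde v}$ is nonzero. We have
\begin{equation}\label{eq:c}
d c = 0 , \qquad \Pi c = c , \qquad c = O(\phi_t) .
\end{equation}
If $p = \infty$, then $c$ is a bounded cocycle. It is exact by (iii), so $c = \Pi c = 0$, which is
absurd. From now on $p < \infty$.

Let $\omega \in \mc W^p$ have degree $k$. As $d$ has closed range in degree $k+1$, there is
$\omega' \in \mc W^p$ of degree $k$ with $d \omega' = d \omega$ and
$\norm{\omega'}_p \leq c_1 \norm{d \omega}_p$, where $c_1$ does not depend on $\omega$. Since
$H^k (L^p) = 0$, the difference $\omega - \omega'$ is exact. Hence $\Pi \omega = \Pi \omega'$ and
\begin{equation}\label{eq:apriori}
\norm{\Pi \omega}_p \leq c_2 \norm{d \omega}_p .
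\end{equation}
The space $\mc A_t x$ has finite dimension and $\mc H$ is dense in $\mc A_t$. So there exists
$\Pi' \in \mc H$ with $\norm{\Pi - \Pi'}_t \leq 1/2$ and $\Pi' x = x$. Then $\Pi' c = c$ and
\begin{equation}\label{eq:apriori2}
\norm{\Pi' \omega}_p \leq c_2 \norm{d \omega}_p + \tfrac12 \norm{\omega}_p .
\end{equation}
We apply this to $\omega = \chi_n c$, where $\chi_n : G/K \to [0,1]$ is smooth, equals 1 on $B_n$ and
vanishes outside $B_{n+2}$. In the archimedean case we arrange that every left invariant derivative
of $\chi_n$ is bounded uniformly in $n$. For instance, one can convolve the indicator function of
$B_{n+1}$ with a fixed $K$-biinvariant bump function.

Since $c = \Pi' c$, every left invariant derivative of $c$ at $g$ is bounded by a multiple of the
integral of $\norm{c}$ over a ball of fixed radius around $g$. The distribution $d$ has compact
support and finite order, so $d (\chi_n c)(g)$ satisfies a bound of the same kind, uniformly in $n$.
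As $dc = 0$, it vanishes unless $|g| - n$ lies in a fixed bounded interval. For $L \geq 2$ we put
\[
N(n) = \norm{c}_{L^p (B_n)} , \qquad a_n = \norm{c}_{L^p (B_{n+L} \setminus B_{n-L})} .
\]
For a sufficiently large $L$, independent of $n$, we obtain
\[
\norm{d (\chi_n c)}_p \leq c_3 a_n , \qquad \norm{\chi_n c}_p \leq N(n-L) + a_n , \qquad
\Pi' (\chi_n c) = c \text{ on } B_{n-L} .
\]
Now \eqref{eq:apriori2} yields $N(n-L) \leq c_4 a_n$, with $c_4 = 2 c_2 c_3 + 1$. Therefore
\[
N(n+L)^p = N(n-L)^p + a_n^p \geq (1 + c_4^{-p}) N(n-L)^p .
\]
As $c \neq 0$, $N(n)$ grows exponentially. This contradicts \eqref{eq:c} and \eqref{eq:growth}.
\end{proof}

\section{$L^p$-cohomology of symmetric spaces}
\label{sec:coh}

In this section $G$ is archimedean and non-compact, with Cartan decomposition
$\mf g = \mf k \oplus \mf p$. We take $\tau_i = \Lambda^i \mf p_\C^*$ and for $d$ the exterior
derivative. Then $H^i (L^r) = L^r H^i (X)$ and $H^i (\pi) = H^i (\mf g, K ; \pi)$.

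Let us check Condition \ref{cond:elliptic}. An invariant elliptic differential operator $D$ of order
$m > 0$ has an invariant parametrix with compactly supported convolution kernel \cite[\S 1]{CoMo}.
That is a $Q_0 \in \mc D$, pseudodifferential of order $-m$, with
$1 - D Q_0 , 1 - Q_0 D \in \mc H$. Take for $D$ the Hodge Laplacian $\Delta$, with $Q_0$ of degree 0,
and put $Q = d^* Q_0$. This has order $-1$, so its kernel is integrable. Moreover
\[
Q_0 d - d Q_0 = Q_0 d (1 - \Delta Q_0) - (1 - Q_0 \Delta) d Q_0 \in \mc H ,
\]
and hence $d Q + Q d = \Delta Q_0 + d^* (Q_0 d - d Q_0) \in 1 + \mc H$.

\begin{lem}\label{lem:k}
The smallest $i$ such that $H^i (\pi) \neq 0$ for some $\pi \in \Irr_t (G)$ is the number $k(t)$
from \eqref{eq:k}.
\end{lem}
\begin{proof}
By the equivalence of (i) and (ii) in Theorem \ref{thm:main}, we may use the $I(\xi)$ with
$\xi \in \Xi_t$ instead of $\Irr_t (G)$. Write $P = {}^0\! M A_P N$ and $K_M = K \cap {}^0\! M$. After
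changing the imaginary part of $\nu$ we may assume that $\delta$ is trivial on $A_P$. By
\cite[Theorem III.3.3]{BoWa},
\[
H^m (I(P,\delta,\nu)) \cong \bigoplus_{\substack{w \in W^P \\ (w \rho_{\mf h}) |_{\mf a_P} = -\nu}} \;
\bigoplus_{i + j = m - \ell (w)} H^i ({}^0 \mf m, K_M ; \delta \otimes F_w) \otimes
\Lambda^j \mf a_{P,\C}^* ,
\]
where $F_w$ is the constituent of $H^{\ell (w)}(\mf n,\C)$ with highest weight
$w \rho_{\mf h} - \rho_{\mf h}$.

Let $\delta^\circ$ be a discrete series representation of the identity component of ${}^0\! M$. By
\cite[\S II.5]{BoWa} the cohomology of $\delta^\circ \otimes F_w$ is concentrated in degree $q_P$. It
is nonzero precisely when $\delta^\circ$ has the infinitesimal character of $F_w^*$, and such
$\delta^\circ$ exist. The discrete series representations of ${}^0\! M$ are the summands of the
representations induced from the various $\delta^\circ$. By Frobenius reciprocity
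$H^* ({}^0 \mf m, K_M ; \delta \otimes F_w)$ is always concentrated in degree $q_P$, and it is nonzero
for some $\delta$. Thus the lowest degree contributed by $(P,w)$ is $\ell (w) + q_P$. The pair $(P,w)$
contributes if and only if $(w \rho_{\mf h}) |_{\mf a_P} \in -t C = tC$.
\end{proof}

The set in \eqref{eq:k} is never empty: for a fundamental parabolic subgroup there is a $w \in W^P$
with $(w \rho_{\mf h}) |_{\mf a_P} = 0$ \cite[\S III.5]{BoWa}.

\begin{thm}\label{thm:coh}
Let $2 < p < \infty$, $t = 1 - 2/p$ and $k = k(t)$.
\begin{enumerate}[\textup{(}a\textup{)}]
\item $L^p H^i (X) = 0$ for $i < k$, and $L^p H^k (X)$ is Hausdorff.
\item If $k(t') = k$ for some $t' < t$, then $L^p H^k (X) \neq 0$.
\item If $k(t') > k$ for all $t' < t$, then $L^p H^k (X) = 0$ and $L^p H^{k+1}(X)$ is not Hausdorff.
\item $L^{p'} H^{\dim X - k}(X) \neq 0$ and $L^{p'} H^i (X) = 0$ for $i > \dim X - k$.
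\end{enumerate}
\end{thm}
\begin{proof}
(a) Combine Lemma \ref{lem:k} with Theorem \ref{thm:main} for $k-1$.

Let $h$ and $\Pi$ be as in Proposition \ref{prop:homotopy}. In degree $k$, $\Pi$ kills the exact forms
and it sends every closed form to a cohomologous one. Hence every class in $L^p H^k (X)$ has a unique
representative which is fixed by $\Pi$.

(b) By Lemma \ref{lem:k} there is a $\pi \in \Irr_{t'}(G) \subset \Irr_t (G)$ with
$H^k (\pi) \neq 0$. As in \eqref{eq:c} we get a nonzero closed $k$-form $c$ with $\Pi c = c$, and now
$c = O(\phi_{t'})$. By \eqref{eq:growth} $c$ is in $L^p$, so it represents a nonzero class.

(c) Suppose that $\omega = \Pi \omega$ is a nonzero closed $L^p$-form of degree $k$. Since
$\Pi \in \mc J$, the components of $\omega$ lie in the $(\mf g,K)$-module $E$ of $K$-finite smooth
vectors in the right regular representation $L^p (G)$. Let $z$ be in the augmentation ideal of
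$Z(\mf g)$. By Wigner's lemma \cite[\S I.4--I.5]{BoWa} $z$ annihilates $H^* (\mf g,K;E)$, so
$z \omega$ is exact. As $z$ commutes with $\Pi$, we find $z \omega = \Pi z \omega = 0$. Therefore the
components of $\omega$ generate a submodule $E_0 \subset E$ of finite length. The form $\omega$ is not
exact, so $H^k (\mf g,K;E_0) \neq 0$. Hence $H^k (\pi) \neq 0$ for some irreducible subquotient $\pi$
of $E_0$.

Test functions separate the finite dimensional $K$-isotypic subspaces of $E_0$. So every matrix
coefficient of $E_0$ has the form $g \mapsto \int \psi (x) f(xg) dx$ with $f \in E_0$ and
$\psi \in C_c^\infty (G)$. In particular all matrix coefficients of $\pi$ are in $L^p (G)$. By
\cite[Theorems 8.47 and 8.48]{Kna}, this is equivalent to strict inequalities for the finitely many
leading exponents of $\pi$, and it implies a bound \eqref{eq:decay} with some $t' < t$ in place of
$t$. Lemma \ref{lem:Langlands} shows that $\pi \in \Irr_{t'}(G)$, so $k(t') \leq k$ by Lemma
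\ref{lem:k}. That contradicts the assumption, and we conclude that $L^p H^k (X) = 0$.

Condition (i) of Theorem \ref{thm:main} fails for $k$, so (iii) fails as well. The only remaining
possibility is that $L^p H^{k+1}(X)$ is not Hausdorff.

(d) Write $n = \dim X$. Since $X$ is complete, the closed operator $d$ on $L^p$-forms of degree $i$
is, up to a sign, the adjoint of $d$ on $L^{p'}$-forms of degree $n-i-1$. By the closed range theorem
and the Hahn--Banach theorem, $L^{p'} H^{n-i}(X) = 0$ if and only if the exact $i$-forms are dense in
the closed $i$-forms in $L^p$ and $L^p H^{i+1}(X)$ is Hausdorff. This holds for $i < k$ by (a), and it
fails for $i = k$ by (a), (b) and (c).
\end{proof}

\begin{ex}
For real hyperbolic space of dimension $n$, \eqref{eq:k} gives $k = \lceil (n-1)/p \rceil$, with jumps
at the numbers $p = (n-1)/j$. This agrees with \cite{Pan}.

For $G = \SL_3 (\R)$ the Borel subgroup contributes only at $t = 1$. A maximal parabolic subgroup has
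$q_P = 1$. Its element $w \in W^P$ of length 0 contributes only at $t = 1$, while the element of
length 1 has $(w \rho_{\mf h}) |_{\mf a_P} = 0$. So $L^p H^2 (X)$ is nonzero and Hausdorff for every
$p \in (2,\infty)$.
\end{ex}

\begin{ex}
Let $G$ be complex. Only the Borel subgroup is cuspidal, $q_P = 0$ and $W^P = W \times W$. The pair
$(w_1,w_2)$ gives the point $\frac12 (w_1 \rho + w_2 \rho)$ of $\mf a_0^*$. Since $C$ is $W$-stable and
$\ell (w_1) + \ell (w_2) \geq \ell (w_1^{-1} w_2)$, we get
\[
k(t) = \min \big\{ \ell (w) : w \in W ,\; \tfrac12 (\rho + w \rho) \in t C \big\} .
\]
For $\SL_4 (\C)$ we scale $\rho$ to $(3,1,-1,-3)$. Then $x \in t C$ means that $|x_i| \leq 3t$ and
$|x_i + x_j| \leq 4t$ for $i \neq j$. Elements of length at most 2 need $t = 1$. In the other lengths
the smallest possible $t$ is attained as follows.
\[
\begin{array}{c|c|c|c|c}
\ell (w) & w \rho & \frac12 (\rho + w \rho) & t & p \\ \hline
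3 & (1,-1,-3,3) & (2,0,-2,0) & 2/3 & 6 \\
4 & (-1,-3,3,1) & (1,-1,1,-1) & 1/2 & 4 \\
5 & (-1,-3,1,3) & (1,-1,0,0) & 1/3 & 3 \\
6 & (-3,-1,1,3) & (0,0,0,0) & 0 & 2
\end{array}
\]
With Theorem \ref{thm:coh} this gives the values stated in the introduction.
\end{ex}

\section{$L^p$-spectra of invariant operators}
\label{sec:spec}

We return to an arbitrary local field and an arbitrary $\tau$. We call $D \in \mc D$ elliptic if there
is a finite measure $Q \in \mc D$ with $1 - QD , 1 - DQ \in \mc H$. In other words, the two-term complex
with differential $D$ satisfies Condition \ref{cond:elliptic}. In the archimedean case this holds for
all invariant elliptic differential operators of positive order, as we recalled in Section
\ref{sec:coh}. In the non-archimedean case it holds for every $D$. If there $J \subset K$ is an open
subgroup and $\tau = \mathrm{ind}_J^K (\mathrm{triv})$, then $\mc D$ is the Hecke algebra of $(G,J)$,
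$L^p_\tau = \ell^p (G/J)$ and $\pi_\tau = \pi^J$.

We regard $D$ as a closed operator on $L^p_\tau$ with domain
$\{ \omega \in L^p_\tau : D \omega \in L^p_\tau \}$, and we denote its spectrum by $\sigma_p (D)$.

\begin{thm}\label{thm:spec}
Let $1 \leq p \leq \infty$ and $t = |1 - 2/p|$. An elliptic $D \in \mc D$ is invertible on $L^p_\tau$
if and only if it is invertible on $I(\xi)_\tau$ for all $\xi \in \Xi_t$. In particular, if
$D - \lambda$ is elliptic for all $\lambda \in \C$, then
\[
\sigma_p (D) = \bigcup\nolimits_{\xi \in \Xi_t} \big\{ \text{eigenvalues of } D \text{ on }
I(\xi)_\tau \big\} .
\]
\end{thm}
\begin{proof}
Suppose that $D$ is invertible on all these $I(\xi)_\tau$. Apply the implication
(ii) $\Rightarrow$ (iv) of Theorem \ref{thm:main} to the two-term complex, with $k = 1$ and with
$\max (p,p')$ in place of $p$. It shows that $D$ is invertible on $L^p_\tau$.

Conversely, suppose that $D$ is invertible on $L^p_\tau$. If $p \geq 2$, Theorem \ref{thm:main} with
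$k = 0$ says that $D$ is injective on the finite dimensional spaces $I(\xi)_\tau$, hence invertible.

Let $p < 2$. The transpose $D^\top (g) = D(g^{-1})^\top$ is an elliptic element for the dual
representation $\tilde \tau$. Suppose that $\omega, D \omega$ are in $L^p$ and that
$\eta, D^\top \eta$ are in $L^{p'}$. Put $R = 1 - QD$ and $R' = 1 - DQ$, so that $R' D = D R \in \mc H$
and $\eta = Q^\top D^\top \eta + R'^\top \eta$. Then
\begin{align*}
\inp{D \omega}{\eta} & = \inp{Q D \omega}{D^\top \eta} + \inp{R' D \omega}{\eta} \\
& = \inp{\omega - R \omega}{D^\top \eta} + \inp{R \omega}{D^\top \eta} = \inp{\omega}{D^\top \eta} .
\end{align*}
It follows that $\norm{\eta}_{p'} \leq \norm{D^{-1}} \, \norm{D^\top \eta}_{p'}$. So $D^\top$ is
injective with closed range on $L^{p'}_{\tilde \tau}$. By Theorem \ref{thm:main} it is invertible on
$\tilde \pi_{\tilde \tau}$ for every $\pi \in \Irr_t (G)$. That space is dual to $\pi_\tau$, so $D$ is
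invertible on $\pi_\tau$. By Lemma \ref{lem:Langlands} it is invertible on every $I(\xi)_\tau$ with
$\xi \in \Xi_t$.
\end{proof}

Finally we make this explicit for Laplacians, in the archimedean case. Equip $X$ with the metric
coming from an invariant bilinear form on $\mf g$, with Casimir element $\Omega$. Then
$\Delta_\tau = -\Omega$ is an elliptic operator on $G \times_K V$. For $\tau = \Lambda^i \mf p_\C^*$ it
is the Hodge Laplacian on $i$-forms, by Kuga's lemma \cite[\S II.2]{BoWa}.

For a cuspidal standard $P = {}^0\! M A_P N$, let $\mc E (P,\tau)$ be the set of discrete series
representations $\delta$ of ${}^0\! M$ with $(\delta \otimes V)^{K \cap {}^0\! M} \neq 0$. By a theorem
of Harish-Chandra this set is finite. Let $\Lambda_\delta$ be the Harish-Chandra parameter of $\delta$
and put
\[
c(\delta) = \norm{\rho_{\mf h}}^2 - \norm{\Lambda_\delta}^2 , \qquad
c_P = \min_{\delta \in \mc E (P,\tau)} c(\delta) , \qquad
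r_P = \max_{P'} \norm{\rho_{P'}} .
\]
Here $P'$ runs over the parabolic subgroups with Levi factor ${}^0\! M A_P$, and
$\rho_{P'} \in \mf a_P^*$ is half the sum of the roots of its unipotent radical. If $G$ is not
cuspidal, we put $\mc E (G,\tau) = \emptyset$.

\begin{thm}\label{thm:Casimir}
For $1 \leq p \leq \infty$, the spectrum $\sigma_p (\Delta_\tau)$ is the union of the finite set
$\{ c(\delta) : \delta \in \mc E (G,\tau) \}$ and the parabolic regions
\[
\big\{ c_P + z^2 \;:\; z \in \C ,\; |\mathrm{Im}\, z| \leq |1 - 2/p| \, r_P \big\} ,
\]
where $P$ runs over the proper cuspidal standard parabolic subgroups with
$\mc E (P,\tau) \neq \emptyset$.
\end{thm}
\begin{proof}
By Frobenius reciprocity, $I(P,\delta,\nu)_\tau \neq 0$ if and only if $\delta \in \mc E (P,\tau)$. The
infinitesimal character of $I(P,\delta,\nu)$ is $\Lambda_\delta + \nu$, so $\Delta_\tau$ acts on this
space by the scalar $c(\delta) - \inp{\nu}{\nu}$. For $P = G$ that gives the finite set.

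Let $P \neq G$. We claim that $\mf a_P^* \cap C$ is the convex hull of the $\rho_{P'}$. Each
$\rho_{P'}$ is the average of a point of $W \rho$ under the Weyl group of the Levi factor, so it lies
in $C$. Conversely, let $x \in \mf a_P^* \cap C$ and let $Y \in \mf a_P$ lie in the closed chamber of
$P'$. Then $\inp{x}{Y} \leq \max_{w \in W} \inp{w \rho}{Y} = \inp{\rho_{P'}}{Y}$. This proves the
claim. As $0 \in C$, the norms of the elements of $\mf a_P^* \cap tC$ fill the interval $[0,t r_P]$.

Write $\nu = x + i y$ with $x,y \in \mf a_P^*$. Choose a unit vector $e$ with $x = \norm{x} e$, and
write $y = y_1 e + y'$ with $y' \perp e$. Then
\[
-\inp{\nu}{\nu} = (y_1 - i \norm{x})^2 + \norm{y'}^2 .
\]
The region $\{ z^2 : |\mathrm{Im}\, z| \leq t r_P \}$ is stable under adding non-negative real numbers.
So it is exactly the set of values of $-\inp{\nu}{\nu}$ with $\mathrm{Re}\, \nu \in tC$. For the same
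reason only the smallest $c(\delta)$ matters. Now apply Theorem \ref{thm:spec}.
\end{proof}

For trivial $\tau$ only the minimal parabolic subgroup occurs, with $c_P = \norm{\rho}^2$ and
$r_P = \norm{\rho}$, and we recover Taylor's theorem \cite{Tay}. For $i$-forms on real hyperbolic
$n$-space with $i < n/2$ we get $c_P = (\frac{n-1}{2} - i)^2$ and $r_P = \frac{n-1}{2}$, in agreement
with \cite{ChLu}.

\end{document}
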